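# Large genus asymptotics for all ψ-class intersection numbers and all Weil–Petersson volumes via a local limit theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit equivalents, as $g\to\infty$, for the Witten–Kontsevich numbers $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$ and for Mirzakhani's volumes $V_{g,n}(L_1,\dots,L_n)$. The relative error is $O(1/g)$ with an absolute constant. Nothing is assumed about $n$, the exponents or the lengths. Both quantities are compared with the normalizing constant of a product-form system of $2g-2+n$ unequal queues, which is then evaluated by a local limit theorem.

## 1 Introduction

Intersection numbers of ψ-classes and Weil–Petersson volumes are the normalizing constants of several models of random surfaces. They obey exact recursions, from which their size is hard to read. We address the following problem.

> *Find equivalents of $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$ and $V_{g,n}(L_1,\dots,L_n)$, as $g\to\infty$, which remain valid however $n$, the $d_i$ and the $L_i$ vary with $g$.*

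For the intersection numbers, Delecroix, Goujard, Zograf and Zorich [4] conjectured a formula for slowly growing $n$. Aggarwal [1] proved it for $n=o(\sqrt g)$ and showed that it can fail beyond that range. Guo, Yang and Zagier [7] obtained an estimate uniform in $n$ for primitive numbers, and an extension allowing insertions of $\tau_0$.

For the volumes, Mirzakhani and Zograf [14] treated $o(\sqrt g)$ cusps, up to a constant which Liu and Xu [11] identified. Wang et al. [16] cover any number of cusps, and also study the coefficients of $V_{g,1}(L)$. Fixed genus is treated by Manin and Zograf [12] and by Hide and Thomas [8].

To our knowledge, no equivalent was known for general exponents when the number of zeros is of order $g$ or more. Nor was one known for that many boundaries of arbitrary lengths. Theorem 2 covers every regime with one formula.

Our method comes from the work of Fayolle and Lasgouttes [6] on closed queueing networks. They write a normalizing constant as the probability that independent, non-identical queues hold a given population. They tune the load so that this population is the mean, and apply a local limit theorem with uniform errors. No convergence of the data is needed. Here the product form is only approximate, and establishing it is the first half of the proof.

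Section 2 states the result. Section 3 derives the product form, and Section 4 evaluates it. Sections 5 and 6 contain applications and remarks. The longer proofs are in the Appendix.

## 2 Setting and view of the main result

### 2.1 Preliminaries

Let $g\ge2$ and put
$$\chi=2g-2,\qquad N=\chi+n,\qquad G=3g-3 .$$
We treat two cases together. Below, $J_1$ and $I_0$ are Bessel functions.

| Case | $Z$ | $X(x)$ | $\phi_i(x)$ |
|---|---|---|---|
| (K) | $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g$, with $\sum d_i=G+n$ | $x$ | $x^{d_i}/d_i!$ |
| (W) | $(2\pi^2)^{-G-n}V_{g,n}(L)$, with $L_i\ge0$ | $\sqrt x\,J_1(2\sqrt x)$ | $I_0(L_i\sqrt x/\pi)$ |

For $u\le v$, set $w=2(v-u)$, $x_s=s^2u+(1-s^2)v$, and
$$\langle f\rangle=\int_0^1f(x_s)\,ds,\qquad 
\mathcal Bf=\int_0^1s^2f'(x_s)\,ds=\sum_{j\ge0}\frac{f^{(j+1)}(u)\,w^j}{(2j+3)!!}.$$
Integration by parts gives $\langle f\rangle=f(u)+w\,\mathcal Bf$. At fixed $v$, we have $\partial_u\langle f\rangle=\mathcal Bf$. Write $B=\mathcal BX$ and $B_i=\mathcal B\phi_i$, regarded as functions of $(u,w)$. Define
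$$\Theta(u,v)=\sum_i\log\langle\phi_i\rangle-N\log\langle X\rangle-(g-1)\log w,\qquad
\Delta=\frac{NX'(u)}{\langle X\rangle}-\sum_i\frac{\phi_i'(u)}{\langle\phi_i\rangle}.$$
The equations $\Theta_u=0$ and $\Theta_u+\Theta_v=0$ read
$$\sum_i\frac{\phi_i(u)}{\langle\phi_i\rangle}=\frac{NX(u)}{\langle X\rangle},\qquad
\sum_i\frac{\langle\phi_i'\rangle}{\langle\phi_i\rangle}=\frac{N\langle X'\rangle}{\langle X\rangle}.\tag{1}$$

**Lemma 1.** *System (1) has a solution with $0\le u<v$, where $v=1$ in case (K) and $v\le\pi^2/4$ in case (W).*

*Proof.* In the first equation, the right side minus the left side is $\le0$ at $u=0$ and equals $\chi$ at $u=v$. In case (K), $\Theta$ is homogeneous of degree $0$, so the first equation implies the second.

In case (W), $X''=-X/x$ lies in $[-1,0)$ on $[0,\pi^2/4]$. Hence $\langle X'\rangle$ is at most its value at $u=0$, namely $\sin(2\sqrt v)/(2\sqrt v)$. In the second equation, the right side minus the left side is therefore $\le0$ at $v=\pi^2/4$. It is positive for small $v$. Apply the Poincaré–Miranda theorem in the variables $(u/v,v)$. ∎

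**Theorem 2.** *Let $(u,v)$ be any solution as in Lemma 1. At this point, put $\mathcal H=\Theta_{uu}$ in case (K) and $\mathcal H=2\pi(\Theta_{uu}\Theta_{vv}-\Theta_{uv}^2)$ in case (W). Then, for $g\ge g_0$,*
$$\boxed{\;Z=\frac{2\,(2g-3+n)!}{\pi\,4^g}\;\frac{e^{\Theta}}{w^{3/2}}\sqrt{\frac{\Delta}{\mathcal H}}\;\Bigl(1+O\Bigl(\frac1g\Bigr)\Bigr).\;}\tag{2}$$
*Both $g_0$ and the implied constant are absolute.*

### 2.2 Informal description of the method

We show that, up to a factor $1+O(1/g)$, the number $Z$ is an integral over $q\in[0,1]$ of a weighted coefficient of
$$B^{-\chi}\prod_{i=1}^nf_i,\qquad f_i=(1-q)\frac{\phi_i(u)}{X(u)}+q\,\frac{B_i}{B}.$$
Each factor is a Laurent series in $(u,w)$ with nonnegative coefficients. The product thus describes $N$ independent queues with two classes of customers, and extracting a coefficient closes the network. System (1) says that both mean populations are correct and that $q$ takes its most likely value.

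When $u/w$ is bounded below, both populations are large and a local Central Limit Theorem applies. When $u/w$ is small, one class may be almost empty, and a change of contour restores a Gaussian integral.

Throughout, $c$ and $C$ are positive constants independent of $g$, $n$ and the data. The same holds for the constants in $O(\cdot)$ and $\asymp$.

## 3 Reduction to a product form

Let $F_g=\sum_n\frac1{n!}\sum_{d}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\,t_{d_1}\cdots t_{d_n}$. We write it $F_g[Y]$, where $Y(x)=x-\sum_dt_dx^d/d!$, and put $\sigma_d=(2d+1)!!\,\partial/\partial t_d$. We use three classical facts.

**(F1)** *String and dilaton equations* [17, 9]. For $g\ge1$, $\partial_{t_0}F_g=\sum_jt_{j+1}\partial_{t_j}F_g$. Equivalently, $F_g[Y]$ is invariant under translation of $x$. At $t_0=0$, we have $F_1=-\frac1{24}\log Y'(0)$, and $F_g[\lambda Y]=\lambda^{-\chi}F_g[Y]$ for $g\ge2$.

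**(F2)** *Virasoro constraints* [17, 5]. At $t_0=0$, for $k\ge1$ and $g\geq 2$,
$$\sum_{j\ge0}\frac{Y^{(j+1)}(0)}{(2j+1)!!}\,\sigma_{j+k+1}F_g=R_k:=\frac12\sum_{a+b=k-1}\Bigl(\sigma_a\sigma_bF_{g-1}+\sum_{m=1}^{g-1}\sigma_aF_m\,\sigma_bF_{g-m}\Bigr).$$
Moreover $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$, $\langle\tau_2\tau_3\rangle_2=29/5760$ and $\langle\tau_2^3\rangle_2=7/240$.

**(F3)** In both cases, $Z=\partial_{z_1}\cdots\partial_{z_n}F_g[X-\sum_iz_i\phi_i]$ at $z=0$. In case (W), this combines Mirzakhani's formula $V_{g,n}(L)=\int\exp(2\pi^2\kappa_1+\frac12\sum L_i^2\psi_i)$ [13] with the fact that inserting $e^{\kappa_1}$ shifts each $t_k$, $k\ge2$, by $(-1)^k/(k-1)!$ [10, 12].

When $Y(0)=0$, introduce coordinates $h_k$ by
$$3\,\mathcal BY(0,w)=e^{-H(w)},\qquad H(w)=\sum_{k\ge0}h_kw^k .$$
Then $F_g$ is $e^{\chi h_0}$ times a polynomial in $h_1,h_2,\dots$, homogeneous of weight $G$ when $h_k$ has weight $k$. So is
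$$\Phi_g=\frac{\Gamma(\chi)}{\pi4^g}[w^G](\mathcal BY)^{-\chi}=A_g\,[w^G]e^{\chi H},\qquad A_g=\frac{3^\chi\Gamma(\chi)}{\pi4^g}.$$
The shape of $\Phi_g$ is suggested by the one-instanton heuristics for matrix models, see [15].

**Proposition 3.** *Each coefficient of $F_g$ in the variables $h_k$ equals the corresponding coefficient of $\Phi_g$ times $1+O(1/g)$, uniformly.*

*Proof.* See Appendix A.2. ∎

The times $t_k$ of case (W) alternate in sign. The next lemma shows that the $h_k$ do not.

**Lemma 4.** *The series $\log(u/X(u))$ and $-\log(3B(u,w))$ have nonnegative coefficients.*

*Proof.* Both vanish in case (K). In case (W), the functions $X(u)/u$ and $3B(0,w)={}_0F_1(;\frac52;-\frac w2)$ are products of linear factors with positive roots. This settles the first series, and the second at $u=0$. Next,
$$B=\sum_{j,p\ge0}\frac{(-1)^{j+p}w^ju^p}{(j+p)!\,p!\,(2j+3)!!}.$$
With $D_1=u\partial_u$ and $D_2=u\partial_u+w\partial_w$, this gives $D_1D_2B=-uB$. So $T=-\log 3B$ satisfies $D_1D_2T=u+(D_1T)(D_2T)$. Induction on the total degree concludes. ∎

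Introduce a third variable $a$, and set
$$e^{\Psi}=w^{1-g}\,\frac{\prod_i(\langle\phi_i\rangle+a\phi_i(u))}{(\langle X\rangle+aX(u))^N},\qquad
\Delta_a=\frac{NX'(u)}{\langle X\rangle+aX(u)}-\sum_i\frac{\phi_i'(u)}{\langle\phi_i\rangle+a\phi_i(u)} .$$

**Theorem 5.** *We have $Z=Z^0(1+O(1/g))$, where $Z^0\ge0$ and, for $a_0=0$ or $a_0=-1$,*
$$Z^0=\frac{\Gamma(N)}{\pi4^g}\oint\frac{dw}{2\pi iw}\oint\frac{du}{2\pi i}\int_{a_0}^\infty\Delta_a\,e^\Psi\,da.\tag{3}$$
*Here $|u|\ll|w|\ll1$, and $a$ runs over the ray where $(a-a_0)X(u)/(\langle X\rangle+a_0X(u))\ge0$.*

*Proof.* Let $Y=X-\sum z_i\phi_i$, and let $u(z)$ be its zero near the origin. It solves $u=(u/X(u))\sum z_i\phi_i(u)$, so it has nonnegative coefficients.

Translate $Y$ by $u(z)$, as in [9, 3, 16]. This preserves $F_g$ and gives
$$H=-\log3B-\log\Bigl(1-\sum_iz_iB_i/B\Bigr)\quad\text{at }u=u(z).$$
By Lemma 4, every $h_k$ has nonnegative coefficients in $z$. Proposition 3 and (F3) now give the first claim, with $Z^0=\partial_{z_1}\cdots\partial_{z_n}\Phi_g$ at $z=0$.

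At $u=u(z)$ we have $w\mathcal BY=\langle Y\rangle+a_0Y(u)$. The residue theorem yields
$$\Phi_g=\frac{\Gamma(\chi)}{\pi4^g}\oint\frac{dw}{2\pi iw^g}\oint\frac{du}{2\pi i}\,\frac{Y'(u)}{Y(u)}\bigl(\langle Y\rangle+a_0Y(u)\bigr)^{-\chi}.$$
The last integrand equals $\chi Y'(u)\int_{a_0}^\infty(\langle Y\rangle+aY(u))^{-\chi-1}da$. Differentiating in each $z_i$ gives (3). ∎

For $a_0=-1$, the substitution $q=wB/(\langle X\rangle+aX(u))$ gives the product form:
$$Z^0=\frac{\Gamma(N)}{\pi4^g}\int_0^1\frac{dq}q\oint\frac{dw}{2\pi iw}\oint\frac{du}{2\pi iX(u)}\,\mathcal A\,e^\Psi,\tag{4}$$
$$e^\Psi=w^{-G}(q/B)^\chi\prod_if_i,\qquad \mathcal A=NX'(u)-\sum_i\frac{\phi_i'(u)}{f_i}.$$

## 4 Local limit theorems

In case (K), deleting an exponent $d_i=1$ divides $Z$ and $\Gamma(N)$ by $N-1$, and changes neither $\Theta$ nor $\Delta$. *From now on, we assume that no $d_i$ equals $1$.*

At a nondegenerate critical point of $\Psi$, define the *Gaussian value* of $\int Ae^\Psi dt_1\cdots dt_m$ to be $(2\pi)^{m/2}Ae^\Psi\det(-\Psi'')^{-1/2}$. Up to sign, it does not depend on the holomorphic coordinates.

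In the coordinates $(a,u,v)$, direct differentiation gives
$$w\Psi_u+(1+a)\Psi_a=-aw\Delta_a .$$
Since $\Psi=\Theta$ at $a=0$, a solution of (1) gives a critical point $(0,u,v)$ of $\Psi$. Differentiating the identity there shows that the $a$-row of $\Psi''$, plus $w$ times its $u$-row, is $(-w\Delta,0,0)$. Hence
$$\det\Psi''=-w\Delta\det\Theta''.$$

In case (K), the integrand is invariant under $(u,v)\mapsto(\lambda u,\lambda v)$, so one circular integration is trivial. We may then freeze either $u$ or $v$. On $v=1$, the remaining form is $\frac{1}{2\pi i}\frac2w\Delta_ae^\Psi\,da\,du$, and the Hessian determinant is $-w\Delta\Theta_{uu}$.

In both cases, the Gaussian value of (3) is, up to sign, the main term of (2).

### 4.1 Light traffic case

**Proposition 6.** *There is an absolute $\epsilon>0$ such that, if the solution of (1) has $u\le\epsilon w$ and $g$ is large, then $Z^0$ equals its Gaussian value times $1+O(1/g)$.*

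*Proof.* See Appendix A.3. ∎

### 4.2 Heavy traffic case

**Proposition 7.** *For each fixed $\epsilon>0$, the same conclusion holds when $u\ge\epsilon w$.*

*Proof.* See Appendix A.4. ∎

Theorem 2 follows from Theorem 5 and these two propositions. The sign, and the positivity of $\Delta/\mathcal H$, are forced by $Z^0\ge0$.

## 5 Scaling and applications

### 5.1 Critical numbers of zeros

Let $n_j$ be the number of exponents equal to $j$.

**Corollary 8.** *If $n_1=0$ and $n_0\le cg$, with $c$ small, then*
$$\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\frac{3^N\Gamma(N)}{\pi4^g\prod(2d_i+1)!!}
\exp\Bigl[-\frac{n_0^2}{6N}-\frac{n_0^3}{N^2}\Bigl(\frac2{27}+\frac{5n_2}{54N}\Bigr)+O\Bigl(\frac{1+n_0}g+\frac{n_0^4}{g^3}\Bigr)\Bigr].$$

*Proof.* Here $N\asymp g$ and $e^{\Theta(0,1)}=3^N/\prod(2d_i+1)!!$. Use
$$\sqrt w\,\langle f\rangle=\int_u^v\frac{f(x)\,dx}{\sqrt{2(v-x)}}.\tag{5}$$
For small complex $u$, it gives
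$$\Theta(u,1)-\Theta(0,1)=-n_0\Bigl(\frac u2+\frac{u^2}4\Bigr)+N\,\frac{3u^2+u^3}8-\frac{5n_2u^3}{16}+O(n_0|u|^3+N|u|^4).$$
There is thus a critical point $u=2n_0/(3N)+O(n_0^2/N^2)$. At this point $2w^{-3/2}\sqrt{\Delta/\Theta_{uu}}=1+O(n_0/N)$. Substitute in (2). ∎

So the zeros become visible at the scale $n_0\asymp g^{1/2}$. From the scale $g^{2/3}$ on, the correction also depends on how the other exponents are distributed.

### 5.2 Surfaces with many boundaries

In case (W), the functions $\Theta/N$ and $\Delta/N$ depend only on the measure $\mu=N^{-1}\sum_i\delta_{L_i}$. Therefore
$$V_{g,n}(L)=(2\pi^2)^{G+n}\,\frac{\Gamma(N)}{4^g\sqrt N}\;b(\mu)\,e^{N\vartheta(\mu)}\bigl(1+O(1/g)\bigr),$$
uniformly in $\mu$, with $b$ and $\vartheta$ read off from (2).

As a check, take $n=0$. Then $u=0$, $v=\pi^2/4$, $\langle X\rangle=1/2$, $\Theta_{uu}=\Delta/w$, $\Theta_{uv}=0$ and $\Theta_{vv}=\chi/v$. We recover $V_{g,0}\sim(2g-3)!\,(4\pi^2)^{2g-3}/\sqrt{\pi g}$, in agreement with [14, 11].

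## 6 General remarks

Theorem 5 uses only that the $\phi_i$ are entire with nonnegative coefficients. Taking $X$ from case (W) and $\phi_i$ monomial, it estimates every coefficient of every polynomial $V_{g,n}(L)$ within a factor $1+O(1/g)$. We have not evaluated the integral (3) in that mixed case.

Formula (2) holds for $n$ arbitrarily large compared with $g$. It is not an equivalent at fixed genus, since its error term decays only with $g$.

## Appendix

### A.1 Laplace's method

**Lemma 9.** *Let $\varphi$ and $A$ be holomorphic and bounded by $C$ on the ball $|t|<r_0$ of $\mathbb C^m$, with $\operatorname{Re}\varphi''(0)\le-cI$. Let $r$ be small in terms of $m,r_0,c,C$. Suppose $\varphi'(t^*)=0$, where $|t^*|$ is small in terms of these constants and $r$. Then, uniformly as $\Lambda\to\infty$,*
$$\int_{t\in\mathbb R^m,\,|t|\le r}Ae^{\Lambda\varphi}\,dt=\frac{(2\pi/\Lambda)^{m/2}e^{\Lambda\varphi(t^*)}}{\sqrt{\det(-\varphi''(t^*))}}\bigl(A(t^*)+O(1/\Lambda)\bigr).$$

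*Proof.* Translate the ball by $t^*$. On the set swept by its boundary, $\operatorname{Re}(\varphi-\varphi(t^*))\le-cr^2/8$, so by Stokes' theorem the change is exponentially small. Then expand at $t^*$. The terms of order $\Lambda^{-1/2}$ are odd and integrate to zero. ∎

### A.2 Proof of Proposition 3

We turn (F2) into an averaging identity and apply it at the smallest index. This last device is Aggarwal's [1], who used it in the variables $t_k$; see also [7].

**Step 1: positive operators.** Put $\partial_k=\partial/\partial h_k$, $e^H=\sum e_iw^i$ and $\beta=\mathcal BY(0,w)$. For a series $f=\sum f_jw^j$, let $\sigma[f]=\sum f_j\sigma_j$. Then $\partial_k=\sigma[w^{k+1}\beta]$.

The left side of (F2) is $\sigma[w^{k+1}\eta]F_g$, with $\eta=3\beta+2w\beta'=(3-2wH')\beta$. Hence
$$3\partial_kF_g=\sum_{j\ge1}2jh_j\,\partial_{j+k}F_g+R_k.\tag{6}$$
The string equation reads $\sigma[\eta]F=0$, and it holds for both $F_g$ and $\sigma_0F_g$. Since
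$$1=3e^H\beta=e_0\eta+\beta\bigl(3(e^H-e_0)+2e_0wH'\bigr),$$
on these functions and at $t_0=0$ we have
$$\sigma_d=3\sum_{i\ge0}e_i\partial_{i+d-1}\quad(d\ge1),\qquad
\sigma_0=3\sum_{i\ge1}e_i\partial_{i-1}+2e_0\sum_{j\ge1}jh_j\partial_{j-1}.$$
We apply the same operators to $\Phi_g$, with $\sigma_0$ acting first in a product. They preserve the coefficientwise order $\preceq$. They lower the degree in $h_1,h_2,\dots$ by at most one.

For $P_{b,m}=[w^m]e^{bH}$, one finds
$$\sigma_dP_{b,m}=3bP_{b+1,m+1-d}+\mathbf 1_{d=0}\,(2m+2-3b)\,e_0P_{b,m+1},$$
and $0\preceq e_0P_{b,m}\preceq P_{b+1,m}$. Let $g\ge3$ and $a+b=k-1$. Since $9(\chi-1)(\chi-2)A_{g-1}=4A_g$,
$$4A_gP_{\chi,G-k}\preceq\sigma_a\sigma_b\Phi_{g-1}\preceq\Bigl(1+\frac{c_{ab}}{\chi-2}\Bigr)4A_gP_{\chi,G-k}.\tag{7}$$
Here $c_{ab}$ is $0$, $2/3$ or $1$ according as none, one or both of $a,b$ vanish. Thus $\sum_{a+b=k-1}c_{ab}\le4/3$. Similarly, for $m\ge2$,
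$$\sigma_a\Phi_m\preceq\frac43\cdot\frac{3^{2m-1}(2m-2)!}{\pi4^m}\,P_{2m-1,3m-2-a}.\tag{8}$$
For $m=1$, the right side also bounds $\sigma_aF_1$, because $\sigma_0F_1=5e_1/24$, $\sigma_1F_1=e_0/8$ and the others vanish.

**Step 2: the averaging identity.** For a partition $\mathbf k=(k_1,\dots,k_l)$ of $G$, put
$$\rho(\mathbf k)=\frac{\partial_{k_1}\cdots\partial_{k_l}F_g|_{h=0}}{A_g\chi^l}.$$
We must show that $\rho=1+O(1/g)$. For one part,
$$\rho(G)=\frac{3\pi(6g-3)!!}{54^g\,g!\,(2g-2)!}=1+O(1/g).$$
The ratio of consecutive terms is $\frac{(2g+1)(36g^2-1)}{36g(g+1)(2g-1)}>1$, so $\rho(G)<1$. In genus two,
$$F_2=e^{2h_0}\Bigl(\tfrac{35}{128}h_3+\tfrac{175}{288}h_1h_2+\tfrac{245}{1152}h_1^3\Bigr),$$
and the three ratios lie in $(0,1)$.

Now let $g\ge3$ and $l\ge2$. Apply $\partial_{k_2}\cdots\partial_{k_l}$ to (6), with $k=k_1$, and divide by $3A_g\chi^l$. We obtain
$$\rho(\mathbf k)=\sum_{i\ge2}\frac{k_i}G\,\rho(\mathbf k^{(i)})+\frac{k_1}G\,\bar\rho+\mathcal E.\tag{9}$$
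Here $\mathbf k^{(i)}$ results from merging $k_1$ with $k_i$. The number $\bar\rho$ is an average of ratios of genus $g-1$ with at most $l+1$ parts.

All ratios involved, including those in $\mathcal E$, have a smaller value of $\chi+l$. Suppose they lie in $[0,M]$, with $M\ge1$. Then
$$0\le\mathcal E\le\frac{2M}{9(g-1)(g-2)}+\frac{0.21\,M^2}{(2g-2)(2g-3)}.\tag{10}$$
The first term is the excess in (7). The second bounds the products in $R_k$. It follows from (8), from
$$\sum_{a+b=k-1}P_{2m-1,3m-2-a}\,P_{2(g-m)-1,3(g-m)-2-b}\preceq P_{\chi,G-k},$$
from $\sum_{m=1}^{g-1}(2m-2)!\,(2g-2m-2)!\le\frac{13}6(2g-4)!$, and from $\frac8{27\pi}\cdot\frac{13}6<0.21$.

**Step 3: boundedness.** By induction, all ratios are nonnegative. Let $M_x$ be the maximum of $1$ and of the ratios with $\chi+l\le x$. Then $M_5=1$.

Since $\chi+l\le5g-5$, we have $M_x\le(1+a_x)M_{x-1}+b_xM_{x-1}^2$ for $x\ge6$. Here $a_x,b_x$ are the two coefficients in (10) at $g=1+\lceil x/5\rceil$. They satisfy
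$$\sum a_x=10/9,\qquad \sum b_x=1.05\,(\log2-\tfrac12)<0.203.$$
The quantity $M_x^{-1}\prod_{6\le y\le x}(1+a_y)$ starts at $1$, and decreases by at most $e^{10/9}b_x$ at step $x$. It therefore stays above $0.38$. Hence $M_x\le8$ and $\mathcal E=O(g^{-2})$.

**Step 4: the rate.** Let $k_1$ be the smallest part, so that $\alpha=k_1/G\le1/l$. Put $\ell(1)=0$, $\ell(l)=l$ for $l\ge2$, and
$$U(g,l)=\frac1g+\frac{3\ell(l)}{g^2}.$$
For $l\ge2$, we have $(1-\alpha)\ell(l-1)+\alpha\ell(l+1)\le\ell(l)-1/3$. Also, uniformly in $l$,
$$\alpha\bigl(U(g-1,l+1)-U(g,l+1)\bigr)\le(\tfrac12+o(1))g^{-2}.$$
So, for large $g$,
$$(1-\alpha)U(g,l-1)+\alpha U(g-1,l+1)\le U(g,l)-\frac1{3g^2}.$$
Choose $K$ large enough to cover $l=1$ and the remaining genera, and so that $\mathcal E\le K/(3g^2)$. Induction on $\chi+l$ in (9) gives $|\rho-1|\le KU(g,l)\le10K/g$. ∎

### A.3 Proof of Proposition 6

Denote the solution of (1) by $(u^*,v^*)$. Measure $x,u,v$ in units of $v^*$, and divide $X$ by $v^*$. This multiplies the integral and its Gaussian value by the same constant. The solution now sits at $v=1$, $u\le2\epsilon$, and $X$ ranges over a compact family. In case (K), $v$ is frozen at $1$ and $\theta=0$ below.

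**Step 1: estimates.** Let $S_i(v)$ and $S_0(v)$ be the values at $u=0$ of $\sqrt w\langle\phi_i\rangle$ and $\sqrt w\langle X\rangle$. Put
$$\Theta_0=\sum_i\log S_i-N\log S_0,\qquad \mu_i=\phi_i'(1)/\phi_i(1).$$
In case (W), $S_i=\sqrt2\sinh(m_i\sqrt v)/m_i$, with $m_i=L_i\sqrt{v^*}/\pi$, and $\mu_i\asymp\min(m_i,m_i^2)$. Also $|S_0|\asymp1$ near $|v|=1$, since the first positive zero of $J_{3/2}$ exceeds $\pi$.

Because $\phi_i'$ increases and $\phi_i'/\phi_i$ decreases, $\langle\phi_i'\rangle/\langle\phi_i\rangle\asymp\mu_i$. For the upper bound, restrict the integral to $s\le1/2$. The second equation of (1) then gives $\sum\mu_i\le CN$. In case (W), it also gives $\sum\mu_i+Nv^*\ge cN$, since $\langle X'\rangle\ge1-v^*$. The product formula for $\sinh$ and Lemma 4 now yield
$$|S_i(e^{i\theta})|\le S_i(1)e^{-c\mu_i\theta^2},\qquad |S_0(e^{i\theta})|\ge S_0(1)e^{cv^*\theta^2}.$$
Hence $\operatorname{Re}\Theta_0(e^{i\theta})\le\Theta_0(1)-cN\theta^2$.

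For $0\le y\le1/16$, let $b_i(y)=e^{\mu_i/8}\phi_i(y)/S_i(1)$. We claim that
$$b_i(y)\le C,\qquad\sum_ib_i(y)\le CN(\sqrt\epsilon+y^2).\tag{11}$$
In case (K), $b_i\le Cy^2$ when $d_i\ge2$, while the first equation of (1) gives $n_0\le C\epsilon N$. In case (W), $b_i\le CS_i(1)^{-1/2}$, and the same equation gives $\sum S_i(1)^{-1}\le C\epsilon N$. The Cauchy–Schwarz inequality finishes the claim.

By (5), for small $u$ and for $v$ near the unit circle,
$$\sqrt w\langle X\rangle=S_0\bigl(1+O(|u|^2)\bigr),\qquad
\sqrt w\bigl(\langle\phi_i\rangle+a\phi_i(u)\bigr)=S_i+O\bigl((|u|+|a|)\phi_i(|u|)\bigr).\tag{12}$$

**Step 2: the contour.** Use (3) with $a_0=0$, and move the outer circle to $v=e^{i\theta}$. No pole is crossed. Take $\xi=X(u)/\langle X\rangle$ as local coordinate in place of $u$, so that $y=a\xi$ runs over $[0,\infty)$.

For each $y$, Cauchy's theorem lets us choose the circle $|\xi|=\min(\sqrt{y/K},r)$. We fix $K$ large, then $r$ small with $Kr^2\le1$, then $\epsilon$ small. The part $y\le Kr^2$ of the contour is the disc
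$$\xi=t_1+it_2,\qquad a=K(t_1-it_2),\qquad t_1^2+t_2^2\le r^2 .$$

**Step 3: the central part.** Near $v=1$, we have $|\log(S_i(v)/S_i(1))|\le C(1+\mu_i)|v-1|$. By (11) and (12), on a fixed polydisc around $(a,\xi,\theta)=0$,
$$\frac{\Psi-\Theta_0(1)}N=\frac{\Theta_0(e^{i\theta})-\Theta_0(1)}N-\log(1+a\xi)+\mathcal R,\qquad|\mathcal R|\le C(|\xi|^2+\sqrt\epsilon).$$
All terms are bounded and holomorphic.

Apply Cauchy's estimates, using the circle $|\xi|=\epsilon^{1/4}$ for mixed derivatives. At the origin, $\mathcal R_{\xi\xi}=O(1)$ and all other second derivatives of $\mathcal R$ are $O(\epsilon^{1/4})$. For $K$ large and $\epsilon$ small, the Hessian in $(t_1,t_2,\theta)$ therefore has uniformly negative definite real part.

The critical point lies within $O(\epsilon)$ of the origin. By (11) and Cauchy's estimates, $\Delta_a/N$ is bounded, and at the critical point it equals $X'(u)/\langle X\rangle+O(\epsilon^{1/4})\ge c$. Lemma 9, with $\Lambda=N$, shows that the ball of radius $r$ contributes the Gaussian value times $1+O(1/N)$. This value has modulus at least $cN^{-1}e^{\Theta_0(1)-CN\sqrt\epsilon}$.

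**Step 4: the remainder.** On the contour, $|\xi|\le|a|\le Kr+y/r$ and $|\xi|^2\le\min(y,1)/K$. Use (11), (12), $n\le N-2$ and the arithmetic–geometric mean inequality. They give
$$|\Delta_ae^{\Psi}|\le CN\,e^{\Theta_0(1)+N(C|\xi|^2-c\theta^2)}\,\frac{\bigl(1+C|a|(\sqrt\epsilon+|\xi|^2)\bigr)^{N-2}}{(1+y)^N}.$$
In the terms of $\Delta_a$ containing $\phi_i'(u)$, we used $|\phi_i'(u)|\le C\phi_i(1/16)$.

With our choice of constants, the base in the numerator is at most $(1+C'\sqrt\epsilon)(1+y/4)$, where $C'$ depends on $K$ and $r$. The whole bound is thus at most
$$CN(1+y)^{-2}\exp\bigl(\Theta_0(1)+N\bigl[C'\sqrt\epsilon-c\theta^2-c\min(y,1)\bigr]\bigr).$$
Outside the ball, $\theta^2+\min(y,1)\ge r^2$. For $\epsilon$ small, the remainder is exponentially small in $N$ compared with the Gaussian value. ∎

### A.4 Proof of Proposition 7

Here $(u,v)$ is the solution of (1), and constants may depend on $\epsilon$. In case (W), put $\iota=1$ and $\delta=u_c-u$, where $u_c$ is the first zero of $X'(x)=J_0(2\sqrt x)$. In case (K), put $\iota=0$ and $\delta=1$.

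**Step 1: orders of magnitude.** On $[u,v]$ we have $x\asymp X(x)\asymp u$.

In case (W), $-X''\asymp1$, and $\langle X'\rangle\ge0$ by (1). So $0<w\le C\delta$. The difference $B-\langle X'\rangle/3$ is the covariance of $s^2$ and $X'(x_s)$, which is at least $cw$. Also $X'(u)/3-Cw\le B\le X'(u)/3$. Thus $B\asymp\delta$.

Moreover $B(tu,tw)>0$ for $0\le t\le1$. By Lemma 4 and Pringsheim's theorem, the series $-\log3B$ converges at $(u,w)$. In (4) we may therefore use the circles $ue^{i\omega}$ and $we^{i\theta}$. In case (K), we freeze $\omega=0$.

The critical value of $q$ is $q_*=wB/\langle X\rangle$, and
$$1-q_*\asymp1,\qquad q_*\asymp\delta w/u\le C\delta^2 .$$
Set
$$\nu_i=\frac{u\phi_i'(u)}{\phi_i(u)},\qquad\lambda_i=\frac{\nu_iw}u,\qquad p_i=1-\frac{\phi_i(u)}{\langle\phi_i\rangle}.$$
These all vanish, with $B_i$, when $\phi_i$ is constant.

Otherwise, the logarithmic derivatives of $\phi_i$ and of $\phi_i'$ have the form $\sum_k(x+r_k)^{-1}$. Here $r_k=0$ in case (K) and $r_k\asymp k^2/L_i^2$ in case (W). Both sums are $\asymp\nu_i/u$ on $[u,v]$. In case (W), so is $\sum_kr_k/(x+r_k)^2$. It follows that
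$$p_i\asymp\min(1,\lambda_i),\qquad1-p_i\le e^{-c\lambda_i},\qquad 1-\frac{\phi_i'(u)}{\langle\phi_i'\rangle}\asymp p_i.$$
It also follows that
$$B_i=\phi_i'(v)\int_0^1s^2e^{-\Lambda_i(s)}ds,\qquad\Lambda_i(0)=0,\quad\Lambda_i'(s)=ws\frac{\phi_i''}{\phi_i'}(x_s)\asymp\lambda_is,\tag{13}$$
and hence that $w\partial_w\log B_i\asymp\lambda_i$.

System (1) gives $\chi+\sum p_i=Nq_*$ and $\sum\nu_i\asymp N\langle X'\rangle$. Consequently
$$N\delta^2\ge cg,\qquad\sum\nu_i\le CN,\qquad\iota Nu+\sum\nu_i\ge cN.\tag{14}$$
By the second equation of (1), the amplitude at the critical point is
$$\mathcal A_*=N\bigl(X'(u)-\langle X'\rangle\bigr)+\langle X\rangle\sum_i\frac{\langle\phi_i'\rangle-\phi_i'(u)}{\langle\phi_i\rangle}\asymp\iota Nw+\sum_ip_i\nu_i .$$
The equation $\Psi_w=0$, in the coordinates $(q,u,w)$, gives
$$g\asymp\iota Nq_*\frac w\delta+\sum_ip_i\lambda_i\asymp\frac wu\,\mathcal A_*.\tag{15}$$

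Next, $\mathcal A_*\ge cNw/u$. This is clear if $\iota u\ge c$. Otherwise $\sum\nu_i\ge cN$ by (14). The indices with $\nu_i\ge c/2$ then carry half of this sum, and they have $p_i\ge c'w/u$. Together with (15), this gives
$$\mathcal A_*\ge c\sqrt{Ng},\qquad Nq_*/\delta\le C\sqrt{Ng}.\tag{16}$$

**Step 2: decay of the characteristic functions.** Write $q=q_*(1+\zeta)$. At $\theta=\omega=0$,
$$e^{\Psi-\Theta}=(1+\zeta)^\chi\prod_i\Bigl(1+\frac{p_i-q_*}{1-q_*}\zeta\Bigr).\tag{17}$$
Its logarithm is concave in $\zeta$. Near $0$ it equals $-\frac12Q\zeta^2(1+O(\zeta))$, where
$$Q=\chi+\sum_i\Bigl(\frac{p_i-q_*}{1-q_*}\Bigr)^2\in[\chi,CN].$$
So (17) is at most $\exp(-cQ\min(\zeta^2,|\zeta|))$. For large $g$, the same bound holds up to a constant after division by $1+\zeta$, since log-concavity is preserved.

A tilde will denote values at $(ue^{i\omega},we^{i\theta})$, with $|\theta|,|\omega|\le\pi$. We claim that
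$$\Bigl|\frac{\tilde\phi_i}{\phi_i}\Bigr|\le e^{-c\nu_i\omega^2},\quad
\Bigl|\frac{\tilde B_i}{B_i}\Bigr|\le e^{-c\nu_i\omega^2-c\lambda_i\theta^2},\quad
\Bigl|\frac X{\tilde X}\Bigr|\le e^{-c\iota u\omega^2},\quad
\Bigl|\frac B{\tilde B}\Bigr|\le e^{-c\iota(u\omega^2+w\theta^2/\delta)}.\tag{18}$$

For the first two bounds, apply to each linear factor the inequality
$$|r+ue^{i\omega}+ye^{i\theta}|^2\le(r+u+y)^2-cr(u\omega^2+y\theta^2).$$
In case (K), the subtracted term is $cuy\theta^2$ instead. Take $y=0$ for $\phi_i$, and $y=w(1-s^2)/2$ for $\phi_i'(x_s)$. It remains to average $e^{-x(1-s^2)}$ under the weight in (13), with $x=c\lambda_i\theta^2$. For $c$ small, $\Lambda_i(s)-x's^2$ is increasing whenever $0\le x'\le x$. The tilted mean of $1-s^2$ is then at least $2/5$, so the average is at most $e^{-2x/5}$.

The third bound, and the $\omega$-part of the fourth, come from the linear terms in Lemma 4. For the $\theta$-part, the terms of order $0$ and $1$ in $w$ show that $-\log3B$ dominates
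$$\sum_{j\ge1}\frac1j\Bigl(\frac u{u_c}\Bigr)^j+\frac w{5u_c}\sum_{j\ge0}\Bigl(\frac u{u_c}\Bigr)^j$$
coefficientwise. For $1\le j\le1/\delta$ we have $1/j\ge cw$. Also $(1-\cos j\omega)+(1-\cos(\theta+j\omega))\ge\frac12(1-\cos\theta)$. Summing over $0\le j\le1/\delta$ proves (18).

Let $p_i(q)=qB_i/(Bf_i)$, so that $p_i(q_*)=p_i$. By (18),
$$|\tilde f_i|\le f_i\,e^{-c(\nu_i+\iota u)\omega^2}\Bigl(1-p_i(q)+p_i(q)e^{-c(\lambda_i+\iota w/\delta)\theta^2}\Bigr).\tag{19}$$
The odds $p_i/(1-p_i)$ are at least $e^{c_1\lambda_i}-1$. Multiplying them by $e^{-c(1+\lambda_i)}$, with $c$ small, thus leaves a probability $\asymp p_i$. Hence, for small $\zeta$, the last bracket is at most $\exp(-c'p_i(\lambda_i+\iota w/\delta)\theta^2)$.

Multiply these bounds and use (14) and (15). When $\zeta$ is not small, use $Q\ge\chi$ instead of the decay in $\theta$. This gives, everywhere on the contour,
$$|e^{\Psi-\Theta}|\le\mathcal M:=\exp\bigl(-c\,[\,Q\min(\zeta^2,|\zeta|)+g\theta^2+N\omega^2\,]\bigr).\tag{20}$$

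**Step 3: the central part.** Consider the complex polydisc $|\zeta|,|\theta|\le c_0$, $|\omega|\le c_0\delta$, with $c_0$ small.

On it, $B$ and $X$ change by factors $1+O(c_0)$. So does each sum $\sum_k(x_s+r_k)^{-1}$, hence each $\Lambda_i(s)$. So does the integral in (13), because $\Lambda_i(s)\asymp\lambda_is^2$. In particular $B_i\ne0$ and $|\partial_\theta\log B_i|\le C\lambda_i$.

Let $y_i=\frac q{1-q}\frac{XB_i}{B\phi_i}$, which equals $p_i/(1-p_i)$ at the centre. Since $\phi_i'(v)=\phi_i'(u)e^{\Lambda_i(1)}$, it changes by a factor $\exp O(c_0(1+\lambda_i))$. So either $\lambda_i$ is bounded and $y_i$ has small argument, or $|y_i|\ge2$. In both cases $|y_i/(1+y_i)|\le Cp_i$.

Thus $\Psi$ is holomorphic on the polydisc, and
$$\Psi=\sum_i\log\frac{\phi_i}X+\Bigl[\chi\log\frac qB-G\log w+n\log(1-q)+\sum_i\log(1+y_i)\Bigr].$$
The first sum depends only on $\omega$ and has second derivative $O(N)$. The bracket varies by
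$$O\Bigl(g+nq_*+\sum_i p_i(1+\lambda_i)\Bigr)=O(Nq_*).$$
Also $\Psi_\theta=O(g)$, by (15). On the half-size polydisc, Cauchy's estimates, (16) and $q_*\le C\delta^2$ give
$$\Psi_{\omega\omega}=O(N),\qquad\Psi_{\omega\zeta},\Psi_{\omega\theta}=O(\sqrt{Ng}),\qquad\Psi_{\theta\theta},\Psi_{\theta\zeta}=O(g).$$
With (17), this yields
$$|\Psi-\Theta|\le Cg|t|^2,\qquad t=\bigl(\zeta\sqrt{Q/g},\ \theta,\ \omega\sqrt{N/g}\bigr).$$
By (14), a ball $|t|<r_0$ of fixed radius lies in the polydisc.

For the amplitude, write
$$\mathcal A=\mathcal A_0+\sum_i\frac{X\phi_i'}{\phi_i}\cdot\frac{q(B_i/B-\phi_i/X)}{f_i},\qquad\mathcal A_0=NX'-\sum_i\frac{X\phi_i'}{\phi_i}.\tag{21}$$
On the ball, $\mathcal A-\mathcal A_0=O(\sum\nu_i(p_i+q_*))=O(\mathcal A_*)$. The function $\mathcal A_0$ varies by $O(N|\omega|)=O(\sqrt{Ng})$. By (16), $\mathcal A/\mathcal A_*$ is bounded.

The Hessian condition of Lemma 9 follows from (20). That lemma, with $\Lambda=g$, shows that a small ball $|t|\le r$ contributes the Gaussian value times $1+O(1/g)$. Apart from the factor $\Gamma(N)e^\Theta/(\pi4^g)$, this value has order $\mathcal A_*(QgN^\iota)^{-1/2}$.

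**Step 4: the remainder.** First let $q\le(1+q_*)/2$ and $|\omega|\le\pi/2$. There,
$$p_i(q)\le2(1+|\zeta|)p_i,\qquad |\tilde X\tilde\phi_i'/\tilde\phi_i|\le C\nu_i,\qquad |\tilde{\mathcal A}_0|\le C(\mathcal A_*+N|\omega|).$$
Apply (18) and (19) to each term of (21), multiplied by $\prod_jf_j$. This gives
$$|\mathcal Ae^{\Psi-\Theta}|\le C\bigl((1+|\zeta|)\mathcal A_*+N|\omega|\bigr)\mathcal M .$$
The factor $(1+\zeta)^{-1}$ in the measure is absorbed as explained after (17). By (16), the integral over $|t|\ge r$ is $O(e^{-cg})\,\mathcal A_*(QgN^\iota)^{-1/2}$.

In the remaining region, either $|\omega|\ge\pi/2$, or $\zeta\ge c/q_*\ge c\sqrt{N/g}$ by (16). For all $q$ we have $\phi_i'(u)\le C(1+\nu_i)f_i$, because $B_i\ge\phi_i'(u)/3$. Also $\phi_i'$ obeys the first bound of (18). The definition of $\mathcal A$ then gives
$$\frac{|\mathcal Ae^{\Psi-\Theta}|}{1+\zeta}\le CN\exp\bigl(-cQ\min(\zeta^2,|\zeta|)-cN\omega^2\bigr).$$
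This region contributes $O(Ne^{-c\sqrt{Ng}})$, which is also negligible. ∎
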